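\documentclass{amsart}
\usepackage{amssymb}
\usepackage[a4paper,margin=1in]{geometry}

\newcommand\mf\mathfrak
\newcommand\mr\mathrm
\newcommand\mc\mathcal
\newcommand\CC{\mathbb C}
\newcommand\OO{\mathbb O}
\newcommand\cO{\check{\mathbb O}}
\newcommand\dd{\mathsf d}
\newcommand\bP{\mathbf P}
\newcommand\bN{\mathbf N}
\DeclareMathOperator\Ad{Ad}
\DeclareMathOperator\ad{ad}
\DeclareMathOperator\Spec{Spec}
\DeclareMathOperator\Sym{Sym}
\DeclareMathOperator\gr{gr}
\DeclareMathOperator\hgt{ht}
\DeclareMathOperator\val{val}
\DeclareMathOperator\Op{Op}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{Example}{Example}[section]
\numberwithin{equation}{section}

\begin{document}

\title{Hitchin bases for Higgs fields with nilpotent residues}
\author{Claude}
\date{Autonomous unpublished manuscript}

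\begin{abstract}
We prove that the base of a Hitchin system of type $\mr A$, $\mr D$ or $\mr E$, with residues in the covers of nilpotent orbits given by refined Barbasch--Vogan duality, is an affine space. This confirms a prediction of Chacaltana, Distler and Tachikawa.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $\mf g$ be a simple complex Lie algebra of type $\mr A$, $\mr D$ or $\mr E$, of rank $r$, and let $G$ be its adjoint group. Let $\{e,h,f\}$ be a principal $\mf{sl}_2$-triple. By Kostant's theorem \cite{Ko}, the algebra $\CC[\mf g]^G$ restricts isomorphically onto the algebra of functions on $\mf c=e+\mf g^f$. We choose homogeneous generators $p_1,\dots,p_r$ of $\CC[\mf g]^G$, of degrees $d_1,\dots,d_r$, which are linear coordinates on $\mf c$, and write
\[
\chi=(p_1,\dots,p_r):\mf g\to\mf c=\CC^r.
\]
It follows that the Hitchin map for holomorphic Higgs fields on a curve maps onto an affine space and has a section \cite{Hi}. This changes when the Higgs field has a simple pole with residue in a given nilpotent orbit. The Laurent coefficients of the $p_j$ then satisfy non-linear relations, the image can be singular, and the fibres can be disconnected.

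Chacaltana, Distler and Tachikawa \cite{CDT} label such a pole by a nilpotent orbit $\cO\subset\mf g$, the residue lying in the Lusztig--Spaltenstein dual orbit $\dd(\cO)$. They predicted that the correct base, which is the Coulomb branch of a theory of class $\mc S$, is a finite cover of the image, depending on $\cO$, and is again a graded affine space.

Let us recall what is known. Baraglia and Kamgarpour \cite{BK} found the image of the parabolic Hitchin map for the classical groups and $\mr G_2$; it is an affine space in type $\mr A$ and can be singular in type $\mr D$. The image in type $\mr D$ and its covers were studied in \cite{BDDP}, and Wang, Wen and Wen \cite{WWW} confirmed the prediction for parabolic $\mr{SO}_{2n}$-Hitchin systems. These works rely on characteristic polynomials. In type $\mr E$ the prediction is supported by explicit calculations of the relations, see for example \cite{CDTr}, but we know of no proof. Note that $\dd(\cO)$ may be a rigid orbit, in which case there is neither a parabolic model nor a deformation of the residue.

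In \cite{CDT} the cover is described by a subgroup of Lusztig's canonical quotient. We use instead the refined duality of Losev, Mason-Brown and Matvieievskyi \cite{LMM}, and take for the base the spectrum of the algebra of \emph{all} regular functions. Let $L\subseteq G$ be a Levi subgroup such that $\cO$ contains a distinguished orbit $\cO_L$ of $\mf l$. Let $\OO_L=\dd(\cO_L)\subset\mf l$, let $\tilde\OO_L$ be its universal $L$-equivariant cover, and put
\begin{equation}\label{eq:X}
X_L=\Spec\CC[\tilde\OO_L],\qquad X=X(\cO)=\Spec\CC\big[G\times^P(X_L\times\mf u)\big],
\end{equation}
where $P=LU$ is a parabolic subgroup. The $G$-variety $X$, with its moment map $\mu:X\to\mf g$, does not depend on $P$ (\cite{Lo}, \cite[Chapter 2]{LMM}). The map $\mu$ is finite, and its image is the closure of $\dd(\cO)$. The local model for Higgs fields $\gamma(t)\,dt/t$ is
\[
\mf X=\{(\xi,\gamma)\in X\times\mf g[[t]]\mid\gamma(0)=\mu(\xi)\}.
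\]
The algebra $R=\CC[\mf X]^{G[[t]]}$ has two gradings: the \emph{degree}, defined by rescaling $\gamma$, and the \emph{weight}, defined by rescaling $t$.

The first main result of the paper is the following analogue of Kostant's theorem.

\begin{Theorem}\label{thm:local}
For every nilpotent orbit $\cO$, the algebra $R$ is a polynomial algebra in countably many bihomogeneous generators. It is a finite module over the subalgebra generated by the coefficients of $\chi(\gamma)$. The degrees and weights of the generators are given by \eqref{eq:char}.
\end{Theorem}

Now let $C$ be a smooth connected projective curve of genus $g\ge2$, let $D=c_1+\dots+c_k$ be a non-empty reduced divisor, and let $\cO_1,\dots,\cO_k$ be nilpotent orbits. Let $\mc M$ be the stack of $G$-bundles $E$ with a Higgs field $\phi\in H^0(C,\mf g_E\otimes\omega_C(D))$ and, for each $i$, a lift of the residue at $c_i$ to $E_{c_i}\times^GX(\cO_i)$. The Hitchin map sends $\mc M$ to $\mc H=\bigoplus_jH^0(C,\omega_C(D)^{d_j})$.

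\begin{Theorem}\label{thm:global}
The Hitchin map factors as $\mc M\to\mc B\to\mc H$, where the second map is finite and $\mc B$ is a graded affine space of dimension
\[
(g-1)\dim G+\tfrac12\sum_i\dim\dd(\cO_i).
\]
The algebra of regular functions on each connected component of $\mc M$ is $\CC[\mc B]$.
\end{Theorem}

In Section \ref{sec:slice} we construct an affine space $S$ which replaces the Kostant slice. It is a local version of the very stable upward flows of Hausel and Hitchin \cite{HH}. Its smoothness comes from Lusztig's conjecture on special pieces, proved in \cite{KP} and \cite{JLSY}. The main difficulty is to show that every function on $S$ extends to an invariant. For distinguished $\cO$ this is done in Section \ref{sec:dist}, where we produce enough invariants from the centre of the affine Kac--Moody algebra at the critical level. In Section \ref{sec:general} we reduce to this case by deforming the residue along the centre of $\mf l$. Theorem \ref{thm:global} is proved in Section \ref{sec:global}. We do not consider the poles twisted by outer automorphisms, or the formulas for central charges, which also appear in \cite{CDT}.

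The base field is $\CC$. For a space $B$ graded by weight we put $H(B)=\sum_nq^n\dim B_n$. All such series below converge for $0<q<1$.

\section{The slice attached to a nilpotent orbit}\label{sec:slice}

\subsection{An attracting set}
Fix a Cartan subalgebra $\mf h\subseteq\mf l$, identified with $\mf h^*$ by the invariant form for which roots have square length $2$. Let $\Phi_L\subseteq\Phi$ be the root systems, $W_L\subseteq W$ the Weyl groups, and $\mf z$ the centre of $\mf l$. Let $2\lambda\in\mf h$ be the semisimple element of an $\mf{sl}_2$-triple for $\cO_L$. Then $\lambda$ is half-integral on $\Phi$. It is integral on $\Phi_L$, since distinguished orbits are even. Let $\mf l=\bigoplus_j\mf l_j$ be the grading by $\ad\lambda$, and put $\mf m=\mf l_0$.

Choose a sufficiently small $\zeta\in\mf z_{\mathbb R}$ on which no root outside $\Phi_L$ vanishes, and put
\[
x=\lambda+\zeta.
\]
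Then $\alpha(x)\in\mathbb Z$ if and only if $\alpha\in\Phi_L$, and $\alpha(x)=0$ if and only if $\alpha$ is a root of $\mf m$. Choose simple roots $\alpha_i$ for which $x$ is dominant. Then $\lambda$ is dominant too, so $0\le\alpha_i(\lambda)\le1$. Let $\mf b=\mf h+\mf n$ be the \emph{negative} Borel subalgebra, and $\rho$ the half-sum of the positive roots. We take $e=\sum_ie_i$, the sum of simple root vectors. Its component $e_M$ in $\mf m$ is a principal nilpotent element of $\mf m$.

We use the following properties of $\dd$ (\cite{Sp}, \cite{BV}). It reverses the closure order. The orbit $\dd^2(\OO)$ is the special orbit whose special piece contains $\OO$. Finally, $\dd$ sends the orbit of a principal nilpotent element of a Levi subalgebra to the Richardson orbit of this Levi subalgebra.

\begin{Lemma}\label{lem:kempf}
\begin{itemize}
\item[(a)] The element $e_M$ lies in the special piece of $\OO_L$.
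\item[(b)] Let $\kappa\in\mf h\cap[\mf l,\mf l]$ be integral on $\Phi_L$. If $\overline\OO_L$ contains a principal nilpotent element of the centralizer $\mf l^\kappa$, then $|\kappa|\ge|\lambda|$, with equality only if $\kappa\in W_L\lambda$.
\end{itemize}
\end{Lemma}
\begin{proof}
(a) The even orbit $\cO_L$ is the Richardson orbit of $\mf m$, hence $\dd^2(Le_M)=\OO_L$.

(b) Applying $\dd$, we see that the closure of the Richardson orbit of $\mf l^\kappa$ contains $\dd^2(\cO_L)$, hence $\cO_L$. So some element of $\cO_L$ lies in the sum of the eigenspaces of $\ad\kappa$ with eigenvalues $\ge1$. The claim now expresses the fact that the cocharacter of an $\mf{sl}_2$-triple is optimal for its nilpotent element, and that optimal cocharacters are conjugate (\cite{Ke}, \cite{Pr}).
\end{proof}

Let $A$ be the Galois group of $\tilde\OO_L\to\OO_L$. The following result is contained in the main theorem of \cite{JLSY} and the discussion accompanying it; see also \cite{KP}, \cite{FJLS}.

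\begin{Theorem}\label{thm:pieces}
The special piece of $\OO_L$ is normal, and its preimage in $X_L$ is smooth.
\end{Theorem}

Fix a point $\xi_0\in X_L$ over $e_M$, and let $\Gamma\subseteq A$ be its stabilizer. Put
\[
Y=\overline\OO_L\cap(e_M+\mf l_{<0}),\qquad\tilde Y=\{\xi\in X_L\mid\lim_{q\to\infty}\lambda(q)\xi=\xi_0\}.
\]
Since $\xi_0$ is a smooth point, $\tilde Y$ is an affine space, closed in $X_L$. The set $\mu^{-1}(Y)$ is the disjoint union of the attracting sets of the points over $e_M$. By normality $A$ permutes these points transitively. Hence $Y=\mu(\tilde Y)$ is irreducible, and $\tilde Y/\Gamma\to Y$ is bijective over $\OO_L$.

For a nilpotent orbit $\OO'\subset\mf l$ put $\delta(\OO')=|\Phi_L^+|-\frac12\dim\OO'$, and let $\delta=\delta(\OO_L)$. The intersection of $\OO'$ with the nilradical of a Borel subalgebra has dimension $\frac12\dim\OO'$ \cite{Sp}. Moving $e_M$ by the positive Borel subgroup of $M$, we deduce that
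\begin{equation}\label{eq:codim}
\dim\big(\OO'\cap(e_M+\mf l_{<0})\big)\le\dim\mf l_{<0}-\delta(\OO').
\end{equation}
The smooth locus of $X_L$ is symplectic, and $\lambda$ preserves the form. The fixed locus of $\lambda$ is finite over the nilpotent cone of $\mf m$ and contains $M\xi_0$, so its dimension at $\xi_0$ is $2|\Phi_M^+|$. Therefore
\begin{equation}\label{eq:dimY}
\dim\tilde Y=\tfrac12\dim\OO_L-|\Phi_M^+|=\dim\mf l_{<0}-\delta.
\end{equation}
By \eqref{eq:codim} and \eqref{eq:dimY}, a general point of $Y$ lies in $\OO_L$. Thus $\tilde Y/\Gamma\to Y$ is finite and birational.

\subsection{The slice}
For $y\in\mf h_{\mathbb R}$ we give $t^n\mf g_\alpha$ the \emph{depth} $n+\alpha(y)$, and $t^n\mf h$ the depth $n$. This defines subalgebras $\mf g_{y,>0}\subset\mf g_{y,\ge0}$ of $\mf g((t))$ and a parahoric subgroup $\bP_y$ with Lie algebra $\mf g_{y,\ge0}$. For $y=x$ the part of depth $0$ is $\Ad(t^{-\lambda})\mf l$, which we identify with $\mf l$. Put
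\[
\mf X_x=X_L\times\mf g_{x,>0}.
\]
To a point $(z,\xi,\beta)\in\mf z\times\mf X_x$ we attach $\gamma=z+\mu(\xi)+\beta\in\mf g_{x,\ge0}$. The group $\bP_x$ acts on $\mf z\times\mf X_x$: it fixes $z$, acts on $\xi$ through $L$, and conjugates $\gamma$.

Let $\mf b_x=t\mf b[[t]]\cap\mf g_{x,\ge0}$, $\mf n_x=t\mf n[[t]]\cap\mf g_{x,\ge0}$ and $\bN=\exp\mf n_x$. Both algebras have $\mf l_{<0}$ as their part of depth $0$. The map $\ad e:\mf n_x\to\mf b_x$ is injective. Choose a complement $V$ to its image which is graded by height and by the power of $t$, and which contains $t^n\mf g^f$ for large $n$. The usual induction on height (\cite{Ko}, \cite{DS}) gives an isomorphism
\begin{equation}\label{eq:DS}
\bN\times(e+\mf z+V)\xrightarrow{\sim}e+\mf z+\mf b_x.
\end{equation}

Let $\mf Y\subset\mf z\times\mf X_x$ be given by the conditions $\xi\in\tilde Y$ and $\gamma\in e+\mf z+\mf b_x$. It is $\bN$-stable, and is the affine space $\mf z\times\tilde Y\times(\mf b_x\cap\mf g_{x,>0})$. Define
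\[
S^{\mf z}=\{\text{points of $\mf Y$ with }\gamma\in e+\mf z+V\}.
\]
Let $S_z$ be the fibre of $S^{\mf z}$ over $z\in\mf z$, and put $S=S_0$. By \eqref{eq:DS} we have $\mf Y\cong\bN\times S^{\mf z}$.

We grade functions on $\mf Y$ and $S^{\mf z}$ by weight, using $t\mapsto qt$, and by degree, using $\gamma\mapsto s\Ad\rho(s)^{-1}\gamma$. The first action lifts to $X_L$ as $\lambda(q)^{-1}$, and the second one lifts after extracting a root of $s$. Both preserve $\tilde Y$. All coordinates have positive degree, and all except $z$ have positive weight.

The algebra $\CC[S^{\mf z}]$ is a graded tensor factor of the polynomial algebra $\CC[\mf Y]$. Hence it is a polynomial algebra over $\CC[\mf z]$. If a generator of degree $\Delta$ and weight $n$ is recorded by $u^\Delta q^n$, then the generators of $\CC[S]$ are counted by
\begin{equation}\label{eq:char}
\operatorname{ch}T^*_{\xi_0}\tilde Y+\sum_{n\ge1}q^n\Big(ru+\sum_{\alpha>0,\ \alpha(x)<n}u^{\hgt\alpha+1}-\sum_{\alpha>0,\ \alpha(x)\le n}u^{\hgt\alpha}\Big).
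\end{equation}
In particular the number of generators of weight $n$ is
\begin{equation}\label{eq:count}
r-\dim\mf l_{-n}+\dim(T^*_{\xi_0}\tilde Y)_n.
\end{equation}
For large $n$ these generators can be taken to be the coefficients of $t^n$ in $\chi(\gamma)$, because their differentials at the origin are the coordinates on $t^n\mf g^f$. So for large $n$ we have
\begin{equation}\label{eq:product}
S=S_{<n}\times t^n\mf c[[t]],\qquad\dim S_{<n}=r(n-1)-\delta,
\end{equation}
and $\chi:S\to t\mf c[[t]]$ is the product of a map $S_{<n}\to t\mf c[[t]]/t^n\mf c[[t]]$ with the identity.

\begin{Theorem}\label{thm:finite}
The algebra $\CC[S^{\mf z}]$ is a finite module over the subalgebra generated by $\CC[\mf z]$ and the coefficients of $\chi(\gamma)$.
\end{Theorem}
\begin{proof}
By \eqref{eq:product} and the graded Nakayama lemma, it suffices to show that the origin is the only point of $S$ with $\chi(\gamma)=0$. At such a point $\gamma\in e+t\mf b[[t]]$, so Kostant's theorem gives $\gamma=\Ad(a^{-1})e$ with $a\in\exp t\mf n[[t]]$. We will show that $a\in\bN$. Then $\gamma=e$ by \eqref{eq:DS}, and $\xi=\xi_0$, which is the only point of $\tilde Y$ over $e_M$.

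By the Iwasawa decomposition, $a=a_+\dot wp$, where $a_+$ is in the positive unipotent subgroup of $G((t))$, $w$ is in the extended affine Weyl group, and $p\in\bP_x$. Put $y=wx$. The set $\Ad(\dot w)(\overline\OO_L+\mf g_{x,>0})$ is closed and stable under the maximal torus and under rescaling. It contains $\Ad(a_+^{-1})e$, which is $e$ plus terms of greater height. Hence it contains $e$. In particular $y$ is dominant.

Write $y=\bar w(x+\nu)$ with $\bar w\in W$ and $\nu$ an integral coweight, and decompose $\lambda+\nu=\kappa+\nu_{\mf z}$ with $\nu_{\mf z}\in\mf z$, $\kappa\perp\mf z$. The part of $e$ of depth $0$ at $y$ is principal in the centralizer of $y$. So $\kappa$ satisfies the hypothesis of Lemma \ref{lem:kempf}(b). Since $\zeta$ is small and $\nu_{\mf z}$ lies in a fixed lattice,
\begin{equation}\label{eq:norm}
|y|^2=|\kappa|^2+|\zeta+\nu_{\mf z}|^2\ge|\lambda|^2+|\zeta|^2=|x|^2,
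\end{equation}
with equality only if $y\in Wx$, that is, $y=x$.

Let $v$ be a highest weight vector, of weight $\varpi$, in an irreducible $G$-module. For a Laurent series $\sum t^nv_{n,\sigma}$ in this module, with $v_{n,\sigma}$ of weight $\sigma$, let $\val_x$ be the least value of $n+\sigma(x)$ on its non-zero terms. This function is $\bP_x$-invariant, so
\[
\val_x(a^{-1}v)=\val_x(\dot w^{-1}v)=\varpi(y).
\]
On the other hand $a^{-1}v$ is $v$ plus terms of lower weight, so $\varpi(y)\le\varpi(x)$. This extends to all real dominant $\varpi$, and $\varpi=x+y$ gives $|y|\le|x|$. By \eqref{eq:norm}, $y=x$. Thus $\val_x(a^{-1}v)=\varpi(x)$.

Take $\varpi$ regular, and let $\sum_{\hgt\alpha=j}b_\alpha(t)f_\alpha$, with $f_\alpha\in\mf g_{-\alpha}$, be the first non-zero component of $\log a^{-1}$. The vectors $b_\alpha f_\alpha v$ are weight components of $a^{-1}v$, and $f_\alpha v\ne0$. Hence $b_\alpha$ vanishes to order at least $\alpha(x)$, and the component lies in $\mf n_x$. We can remove it by multiplying $a^{-1}$ on the left by an element of $\bN$, which does not change $\val_x(a^{-1}v)$. By induction on $j$, $a\in\bN$.
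\end{proof}

\section{Invariants for distinguished orbits}\label{sec:dist}

In this section $\cO$ is distinguished, so that $L=G$, $x=\lambda$ and $X_L=X$. We write $\OO=\dd(\cO)$ and $\mf g_j=\mf l_j$. Conjugation by $t^\lambda$ identifies $\mf X_x$ with $\mf X$ and $\bP_x$ with $G[[t]]$, and preserves both gradings on invariants. The group $A$ acts on $\mf X$, commuting with $G[[t]]$, and $\Gamma$ preserves $S$.

\begin{Theorem}\label{thm:dist}
If $\cO$ is distinguished, then the restriction map $R\to\CC[S]$ is an isomorphism.
\end{Theorem}

\subsection{Density of the slice}
The \emph{codimension} of an irreducible closed subset $Z\subseteq t\mf c[[t]]$ is the limit of the non-decreasing sequence of codimensions of its images modulo $t^n$. If it is finite, then $Z$ is the full preimage of its image for large $n$. If moreover $Z$ is homogeneous for the weight, then its codimension is the order of vanishing at $q=1$ of the rational function $H(\CC[Z])/H(\CC[t\mf c[[t]]])$.

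For a nilpotent orbit $\OO'$ let $\mf c(\OO')$ be the closure of $\chi(\OO'+t\mf g[[t]])$.

\begin{Lemma}\label{lem:dense}
\begin{itemize}
\item[(a)] The codimension of $\mf c(\OO')$ is at least $\delta(\OO')$.
\item[(b)] The set $\mf c(\OO)$ has codimension $\delta$, and the map $R\to\CC[S]$ is injective.
\end{itemize}
\end{Lemma}
\begin{proof}
(a) The tangent space to $\OO'+t\mf g[[t]]$ at $\gamma$ is $[\mf g,\gamma]+t\mf g[[t]]$. Its image under $d\chi$ is the $\CC[[t]]$-module $\Lambda=d\chi_\gamma(t\mf g[[t]])$. The colength of $\Lambda$ in $t\mf c[[t]]$ is the order of vanishing of $dp_1\wedge\dots\wedge dp_r$ along $\gamma$. By Kostant's identity (\cite{Ko}; see also \cite{PPY}), the coordinates of this $r$-form are, up to non-zero constants, the Pfaffians of size $2|\Phi^+|$ of the skew form $(\gamma,[\cdot,\cdot])$.

Over $\CC[[t]]$ this skew form is a sum of $|\Phi^+|$ hyperbolic planes multiplied by $t^{a_i}$, where $0\le a_i\le\infty$, and of a zero form. Exactly $\delta(\OO')$ of the $a_i$ are non-zero. So $\Lambda$ has colength $\sum a_i\ge\delta(\OO')$, with equality only if all $a_i\le1$. For $n>\delta(\OO')$, the differential of $\chi$ modulo $t^n$ therefore has corank at least $\delta(\OO')$ everywhere.

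(b) By Theorem \ref{thm:finite} and \eqref{eq:product}, $\chi(S)$ is closed of codimension $\delta$. It lies in $\mf c(\OO)$, so it equals $\mf c(\OO)$ by (a).

At a general point $s\in S$ the residue lies in $\OO$, and $d\chi(T_sS)$ has codimension $\delta$. Hence $d\chi(T_sS)=\Lambda$ and all $a_i\le1$. The latter means that $\gamma$ is regular in $\mf g((t))$ and that
\[
\ker d\chi_\gamma\cap t\mf g[[t]]=[\mf g((t)),\gamma]\cap t\mf g[[t]]\subseteq[\mf g[[t]],\gamma].
\]
It follows that $T_s\mf X=T_sS+[\mf g[[t]],\gamma]$. So $G[[t]]\cdot S$ is dense in $\mf X$ modulo every power of $t$.
\end{proof}

\subsection{Opers}
The next statement is the central step of the proof.

\begin{Proposition}\label{prop:opers}
The restriction map $R^A\to\CC[S]^\Gamma$ is an isomorphism.
\end{Proposition}

We need three known results.

\begin{itemize}
\item[(Q)] \cite[Chapters 5 and 9]{LMM} There is a filtered algebra $\mc U$ with $\gr\mc U=\CC[X]$, the canonical quantization, and a homomorphism $U(\mf g)\to\mc U$ quantizing $\mu$, whose kernel has infinitesimal character $\lambda$. The action of $A$ lifts to $\mc U$ and fixes the image of $U(\mf g)$.
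\item[(Z)] (\cite{FF}, \cite{BD}, \cite{F}) The centre $\mf Z$ of the completed enveloping algebra of $\hat{\mf g}$ at the critical level is the algebra of functions on the space $\Op$ of opers
\[
t\partial_t+v(t),\qquad v\in\mf c((t))=e+\mf g^f((t)).
\]
Here $\mf g$ is identified with its Langlands dual, and $\Op$ is the quotient of $t\partial_t+e+\mf b((t))$ by $\exp\mf n((t))$. The Poisson bracket on $\mf Z$ defined by varying the level is a non-zero multiple of the Drinfeld--Sokolov bracket. The coefficient of $t^n$ in $p_j(v)$ has weight $n$ and order $d_j$. Its symbol is the coefficient of $t^n$ in $p_j(\gamma)$, up to a common rescaling of $\gamma$. On a vector killed by $t\mf g[[t]]$ and having infinitesimal character $\lambda$, the centre acts through the functions on
\[
\Op_\lambda=\{v\in\mf c[[t]]\mid v(0)=\chi(\lambda)\}\cong t\mf c[[t]].
\]
(Signs do not matter here, because $-\lambda\in W\lambda$.)
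\item[(KL)] \cite{Y} The Kazhdan--Lusztig map is injective. This map \cite{KL} sends $\OO'$ to the conjugacy class in $W$ which is the type of the centralizer of a general element of $\OO'+t\mf g[[t]]$.
\end{itemize}

The type of the centralizer of a regular semisimple $\gamma$ depends only on $\chi(\gamma)$. So (KL) implies that $\OO'$ is determined by $\mf c(\OO')$.

\begin{proof}[Proof of Proposition \ref{prop:opers}]
\emph{Step 1: the support.} Let $\mathbb M$ be the $\hat{\mf g}$-module of critical level induced from $\mc U^A$, on which $\mf g[[t]]$ acts by left multiplication through $\mf g$. It is also a right $\mc U^A$-module. For the PBW filtration we have $\gr\mathbb M=\CC[\mf X]^A$. Let $J\subset\mf Z$ be the annihilator of $\mathbb M$, and put $\mc E=\mf Z/J$. Then $a\mapsto a\cdot1$ embeds $\mc E$ in $\mathbb M$, and we give $\mc E$ the induced filtration.

The vector $a\cdot1$ is invariant under the adjoint action of $\mf g[[t]]$, so its symbol lies in $R^A$. If $a\cdot1=\sum u_i\otimes u_i'$ with $u_i\in U(t^{-1}\mf g[t^{-1}])$ and $u_i'\in\mc U^A$, then $ab\cdot1=\sum u_i(b\cdot1)u_i'$. Hence symbols multiply, and $\mc E$ is a domain. By (Z) and Lemma \ref{lem:dense},
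\begin{equation}\label{eq:sandwich}
\CC[\mf c(\OO)]\subseteq\gr\mc E\subseteq R^A\subseteq\CC[S]^\Gamma.
\end{equation}
Thus $\Sigma=\Spec\mc E$ is an irreducible closed subset of $\Op_\lambda$. Compare Hilbert series in \eqref{eq:sandwich}. The first inclusion shows that the image of $\Sigma$ modulo any $t^n$ has codimension at most $\delta$. The other inclusions and \eqref{eq:product} then show that $\Sigma$ has codimension exactly $\delta$.

As in \cite{BD}, the ideal $J$ is closed under the Poisson bracket. Indeed, $\mathbb M$ has a flat deformation $\mathbb M_\epsilon$, obtained by inducing at the critical level plus $\epsilon$. Lifts of $a,b\in J$ map $\mathbb M_\epsilon$ into $\epsilon\mathbb M_\epsilon$. So their commutator maps it into $\epsilon^2\mathbb M_\epsilon$, which means that $\{a,b\}\in J$.

\emph{Step 2: residues.} Following \cite{FG}, consider
\[
\mc D=t^\lambda(t\partial_t+\lambda+e+\mf b_x)t^{-\lambda}=t\partial_t+\sum_it^{\alpha_i(\lambda)}e_i+\mf g_{<0}+t\mf b[[t]].
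\]
We claim that $\mc D\cong\bN\times\Op_\lambda$, compatibly with weights. As in \eqref{eq:DS}, the space $t\partial_t+\lambda+e+V$ is a slice for $\bN$. It suffices to show that its map to $\Op_\lambda$ has bijective differential at the origin in each weight $n$. This differential is the natural map between the cokernels of $n+\ad(\lambda+e)$, viewed as a map $\mf n\cap\mf g_{\ge-n}\to\mf b\cap\mf g_{\ge-n}$ and as a map $\mf n\to\mf b$. It is bijective because $n+\ad(\lambda+e)$ is invertible on $\mf g/\mf g_{\ge-n}$.

An operator in $\mc D$ has a nilpotent residue in $e_M+\mf g_{<0}$. Let $\Sigma'\subseteq\mc D$ be the preimage of $\Sigma$, let $Y'$ be the closure of the set of its residues, and let $\OO'$ be the orbit of a general point of $Y'$.

\emph{Step 3: $\delta(\OO')\ge\delta$.} Let $\nabla$ be a general point of $\Sigma'$, with residue $\eta\in\OO'$. Let $T\subseteq T_0\subset\mf b((t))$ be the preimages of the tangent spaces to $\Sigma$ and $\Op_\lambda$ at $\nabla$. Then $\dim T_0/T=\delta$, and
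\[
T_0=\mf g_{<0}+t\mf b[[t]]+[\nabla,\mf n((t))],\qquad T\supseteq[\nabla,\mf n((t))].
\]
We use the pairing $\langle\psi,\psi'\rangle=\operatorname{Res}(\psi,\psi')\,dt/t$ on $\mf g((t))$. The space $T^\perp$ is the closed span of $\mf n((t))$ and the gradients $da$, $a\in J$. The Drinfeld--Sokolov bracket is $\{a,b\}(\nabla)=\langle[\nabla,da],db\rangle$. So Step 1 gives
\begin{equation}\label{eq:coiso}
[\nabla,T^\perp]\subseteq T.
\end{equation}

Since $\eta$ is nilpotent, $\ad\nabla$ is bijective on $t\mf g[[t]]$ and on $\mf g((t))/\mf g[[t]]$. Write $\beta\in t\mf b[[t]]$ as $[\nabla,\psi]$ with $\psi\in t\mf g[[t]]$. Then $\psi$ is orthogonal to $\mf g[[t]]$, and also to $[\nabla,\mf n((t))]$, since $\beta\perp\mf n((t))$. So $\psi\in T_0^\perp$, and $\beta\in T$ by \eqref{eq:coiso}. Therefore
\[
T=T'+t\mf b[[t]]+[\nabla,\mf n((t))],\quad\text{where }T'=T\cap\mf b\supseteq[\eta,\mf n].
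\]
The space $T'$ has codimension $\delta$ in $T_0\cap\mf b=\mf g_{<0}+[e_M,\mf n\cap\mf m]$. Hence $\dim T'=|\Phi^+|-\delta$.

Let $\psi_0\in\mf g$ be orthogonal to $T'$. Then $[\eta,\psi_0]\in\mf b$. There is a unique $\psi\in\psi_0+t\mf g[[t]]$ with $[\nabla,\psi]=[\eta,\psi_0]$, and it is orthogonal to all three summands of $T$. By \eqref{eq:coiso}, $[\eta,\psi_0]\in T'$. So the orthogonal complement of $T'$ in $\mf g$ is isotropic for the form $(\eta,[\cdot,\cdot])$, whose rank is $\dim\OO'$. This gives $\dim T'\ge\frac12\dim\OO'$, as required.

By \eqref{eq:codim}, $Y'$ now has codimension at least $\delta$ in $e_M+\mf g_{<0}$. Since $\Sigma'$ has codimension $\delta$ in $\mc D$, we conclude that $Y'$ has codimension exactly $\delta$, and that $\Sigma'$ consists of all operators in $\mc D$ with residue in $Y'$.

\emph{Step 4: $\OO'=\OO$.} For $\hbar\in\CC^\times$ let $\hbar\cdot v$ be obtained from $v$ by multiplying its $j$-th coordinate by $\hbar^{d_j}$. By (Z), the top degree part of each equation of $\Sigma$ vanishes on $\mf c(\OO)$. So $\{0\}\times\mf c(\OO)$ lies in the closure of
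\[
\{(\hbar,\hbar\cdot v)\mid\hbar\ne0,\ v\in\Sigma\}\subset\CC\times\mf c[[t]].
\]
The operator $\hbar t\partial_t+\hbar\cdot v$ is conjugate to $\hbar(t\partial_t+v)$ by $\rho(\hbar)$. Hence for every point $(\hbar,v')$ of this set there is $b\in G[[t]]t^{-\lambda}G[[t]]$ such that
\begin{equation}\label{eq:lattice}
b^{-1}(\hbar t\partial_t+v')b\in\hbar t\partial_t+\overline{\OO'}+t\mf g[[t]].
\end{equation}
Let $bG[[t]]$ vary in the closure of the corresponding orbit in the affine Grassmannian, which is a projective variety. Condition \eqref{eq:lattice} is then closed and involves finitely many coefficients of $v'$. So it can also be satisfied for $\hbar=0$ and any $v'\in\mf c(\OO)$. This gives $\mf c(\OO)\subseteq\mf c(\OO')$. By Lemma \ref{lem:dense} and Step 3 the two sets coincide, and $\OO'=\OO$ by (KL).

\emph{Step 5: conclusion.} Now $Y'\subseteq Y$, and $Y'=Y$ by \eqref{eq:dimY}. So we have isomorphisms preserving weights
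\[
\bN\times\Sigma\cong Y\times t\mf b[[t]],\qquad\bN\times S/\Gamma\cong\tilde Y/\Gamma\times t\mf b[[t]].
\]
Since $\tilde Y/\Gamma\to Y$ is finite and birational, $H(\CC[S]^\Gamma)/H(\mc E)\to1$ as $q\to1$. By \eqref{eq:sandwich}, also $H(\CC[S]^\Gamma)/H(R^A)\to1$. An element of $\CC[S]^\Gamma$ of weight $n$ outside the fraction field of $R^A$ would make this ratio at least $1+q^n$. So the two algebras have the same fraction field. They coincide, because $R^A$ is normal and the extension is finite by Theorem \ref{thm:finite}.
\end{proof}

\subsection{The component group}

\begin{Proposition}\label{prop:faithful}
The group $A$ acts faithfully on $R$.
\end{Proposition}
\begin{proof}
Fix $\eta\in\OO$ and let $K$ be the identity component of its centralizer $G^\eta$, so that $\tilde\OO=G/K$ and $A=G^\eta/K$. Let $\gamma_1$ be the coefficient of $t$ in $\gamma$. An element $F\in\Sym(\mf g^\eta)^K$ defines the function $(bK,\gamma)\mapsto F(\Ad(b^{-1})\gamma_1)$ on $\mf X$. It is $G[[t]]$-invariant, because $[\mf g,\eta]$ is orthogonal to $\mf g^\eta$. So it suffices to show that $A$ acts faithfully on $\Sym(\mf g^\eta)^K$.

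In type $\mr A$ we have $\OO=0$, and there is nothing to prove.

In type $\mr D$ the partition of $\cO$ consists of an even number of distinct odd parts. Transposing it and taking the $\mr D$-collapse \cite{CM}, we find that every part $p$ of the partition of $\OO$ has even multiplicity $m_p$. The group $A$ is the group of components of $\mr S\big(\prod_{p\text{ odd}}\mr O_{m_p}\big)$. In the vector representation let $W_p=\ker\eta\cap\operatorname{im}\eta^{p-1}$. This space has even dimension, and $\Lambda^2W_p\subseteq\mf g^\eta$. The Pfaffian in $\Sym(\Lambda^2W_p)$ is $K$-invariant. The group $A$ acts on it by the product of the determinants of the factors $\mr O_{m_{p'}}$ with $p'\ge p$. These characters separate the elements of $A$.

In type $\mr E$, the orbits dual to distinguished ones and having $A\ne1$ are listed in Table \ref{tab:top}. Let $\mf g=\bigoplus_{j\le m}\mf g(j)$, $\mf g(m)\ne0$, be the grading defined by an $\mf{sl}_2$-triple with $\eta\in\mf g(2)$. Then $\mf g(m)\subseteq\mf g^\eta$, and the unipotent radical of $K$ acts trivially on it. The action of the reductive centralizer on $\mf g(m)$ is known from the theory of cyclic elements (\cite{EKV}, \cite[Table 1]{JK}; see also \cite{LT}), and is shown in the table.

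\begin{table}[ht]
\caption{Duals of distinguished orbits in type $\mr E$ with $A\ne1$}\label{tab:top}
\begin{tabular}{l|l|c|c|l}
$\OO$&$\mf g$&$A$&$m$&$\mf g(m)$\\
\hline\hline
$\mr A_2$&$\mr E_6,\mr E_7,\mr E_8$&$S_2$&4&sign representation of $A$\\
$\mr A_2+\mr A_1$&$\mr E_8$&$S_2$&4&sign representation of $A$\\
$2\mr A_2$&$\mr E_8$&$S_2$&4&$\CC^7\oplus\CC^7$ for $\mr G_2\times\mr G_2$, swapped by $A$\\
$\mr D_4(a_1)$&$\mr E_7,\mr E_8$&$S_3$&6&irreducible $A$-module of dimension 2\\
$\mr D_4(a_1)+\mr A_1$&$\mr E_8$&$S_3$&6&irreducible $A$-module of dimension 2\\
$\mr E_8(a_7)$&$\mr E_8$&$S_5$&10&irreducible $A$-module of dimension 4\\
\hline
$\mr D_4(a_1)+\mr A_2$&$\mr E_8$&$S_2$&6&adjoint representation of $\mr A_2$
\end{tabular}
\end{table}

In all rows but the last, $A$ acts faithfully already on $\Sym(\mf g(m))^K$.

In the last row write $\eta=\eta_1+\eta_2$ in a Levi subalgebra with derived algebra $\mf k_1\oplus\mf k_2$ of type $\mr D_4+\mr A_2$. Let $w$ span $\mf k_2(4)$. The centralizer of $\mf k_1$ is of type $\mr D_4$, and in it $\eta_2$ has partition $(3,3,1,1)$. By the case of type $\mr D$, there is $b\in G^\eta$ which acts trivially on $\mf k_1$ and sends $w$ to $-w$.

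Consider the projection $(\mf g^\eta)^*\to\mf g(6)^*=\mf g(-6)\cong\mf{sl}_3$. The subspace $\mf k_1(-6)$ is a Cartan subalgebra of this $\mf{sl}_3$; let $E$ be a regular element of it. The stabilizer of $E$ in $K$ is generated by the unipotent radical of $K$ and the centre of the Levi subgroup. The centre fixes $w$. The unipotent radical changes $w$ by elements of $[\mf g(2),w]\subseteq\mf g(6)$, and $E$ vanishes on these because $[w,E]=0$. So the linear function $w$ on the fibre over $E$ is invariant under the stabilizer, while $b$ fixes $E$ and changes the sign of $w$. Hence $b$ does not preserve the general $K$-orbit in $(\mf g^\eta)^*$, and by Rosenlicht's theorem it moves a rational $K$-invariant. Since $K$ has no non-trivial characters, this invariant is a ratio of polynomial invariants.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:dist}]
We have $R^A=\CC[S]^\Gamma\subseteq R\subseteq\CC[S]$. The rank of $R$ over $R^A$ is $|A|$ by Proposition \ref{prop:faithful}, and the rank of $\CC[S]$ is at most $|\Gamma|\le|A|$. So $\Gamma=A$, and $\CC[S]$ is a finite extension of the normal domain $R$ with the same fraction field.
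\end{proof}

\begin{Example}
Let $\mf g=\mf{so}_8$ and let $\cO$ be subregular, so that $\OO$ is the minimal orbit and $e_M\in\OO$. Then $\operatorname{ch}T^*_{\xi_0}\tilde Y=3u^2q+u^5q^3$, and \eqref{eq:char} equals $(u^2q+2u^4q^3+u^6q^4)/(1-q)$.

Now let $\cO=\mr E_8(a_4)$. Then $\OO$ is the rigid orbit $\mr A_2+\mr A_1$, the element $e_M$ is of type $4\mr A_1$, and the transverse slice to its orbit in $\overline\OO$ is $\CC^8/\{\pm1\}$ \cite{FJLS}. The non-trivial element of $A$ therefore changes the sign of exactly four generators of $R$. So $\Spec R^A$ is the product of $\CC^4/\{\pm1\}$ with an affine space. This shows that Theorem \ref{thm:local} fails if the cover is replaced by the orbit itself.
\end{Example}

\section{Invariants for arbitrary orbits}\label{sec:general}

We return to an arbitrary orbit $\cO$, and put $R_x=\CC[\mf X_x]^{\bP_x}$.

\begin{Theorem}\label{thm:slice}
The restriction map $R_x\to\CC[S]$ is an isomorphism.
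\end{Theorem}
\begin{proof}
Let $\mf X_L=X_L\times t\mf l[[t]]$ and $R_L=\CC[\mf X_L]^{L[[t]]}$. Apply Theorem \ref{thm:dist} to the simple factors of $\mf l$; the centre contributes $\dim\mf z$ generators in each positive weight. We find that $R_L$ is a polynomial algebra, with the number of generators of weight $n$ given by \eqref{eq:count}. Thus $H(R_L)=H(\CC[S_z])$ for all $z\in\mf z$.

Embed $\mf X_L$ in $\mf X_x$ and $L[[t]]$ in $\bP_x$ by conjugation with $t^{-\lambda}$. Let $\mf z^\circ\subseteq\mf z$ be the set where no root outside $\Phi_L$ vanishes. For $z\in\mf z^\circ$ the operator $\ad(z+\mu(\xi))$ is invertible on the part of $\mf l^\perp((t))$ of any given depth. So the components of $\gamma$ in $\mf l^\perp((t))$ can be removed by conjugation, one depth at a time, and
\[
\bP_x\times^{L[[t]]}(\mf z^\circ\times\mf X_L)\cong\mf z^\circ\times\mf X_x.
\]
Hence $\CC[\mf z^\circ\times\mf X_x]^{\bP_x}=\CC[\mf z^\circ]\otimes R_L$.

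For $z\in\mf z^\circ$ restriction now gives a homomorphism $R_L\to\CC[S_z]$ preserving weights. It is finite by Theorem \ref{thm:finite}. If it killed a non-zero element of weight $n$, we would have
\[
H(\CC[S_z])\le Q(q)(1-q^n)H(R_L),\qquad0<q<1,
\]
for some polynomial $Q$, which is impossible as $q\to1$. So it is injective, and therefore bijective. Thus in each weight the restriction map
\begin{equation}\label{eq:generic}
\CC[\mf z^\circ\times\mf X_x]^{\bP_x}\to\CC[\mf z^\circ]\otimes_{\CC[\mf z]}\CC[S^{\mf z}]
\end{equation}
is a fibrewise bijective map of free $\CC[\mf z^\circ]$-modules of finite rank. It is therefore an isomorphism.

The inverse of \eqref{eq:generic} sends any element of $\CC[S^{\mf z}]$ to a function which, by Theorem \ref{thm:finite}, is integral over $\CC[\mf z\times\mf X_x]$. By normality this function is regular on $\mf z\times\mf X_x$. Setting $z=0$, we obtain a subalgebra $B\subseteq R_x$ which contains the coefficients of $\chi(\gamma)$ and restricts isomorphically onto $\CC[S]$.

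We claim that every $F\in R_x$ is algebraic over $B$. Let $\gamma_0\in\mf g((t))$ be regular semisimple. Any $\gamma$ with $\chi(\gamma)=\chi(\gamma_0)$ is $G((t))$-conjugate to $\gamma_0$, because tori over $\CC((t))$ have trivial $H^1$. The pairs consisting of $b\in G((t))$ and a point of $\mf X_x$ with $\Ad(b)\gamma=\gamma_0$, taken modulo $\bP_x$, form an ind-variety which is finite over $G((t))/\bP_x$. It is a countable union of projective varieties, and $F$ is regular on it. So $F$ takes countably many values on the fibre of $\chi$ over $\chi(\gamma_0)$.

Choose a countable field of definition and a point of $\mf X_x(\CC)$ generic over it. If $F$ were transcendental over the coefficients of $\chi$, then automorphisms of $\CC$ would move this point within its fibre and give uncountably many values of $F$. This proves the claim.

Finally, let $F\in R_x$ be non-zero. It satisfies an equation over $B$ with non-zero constant term. This term does not vanish on $S$, so neither does $F$. Hence restriction to $S$ is injective, and $R_x=B$.
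\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:local}]
Let $y\in\lambda+\mf z_{\mathbb R}$. The reductive quotient $G_y$ of $\bP_y$ has $L$ as a Levi subgroup. Define $X_y$ by \eqref{eq:X} with $G_y$ in place of $G$; as before, it does not depend on the parabolic subgroup. Put $\mf X_y=X_y\times\mf g_{y,>0}$.

If $y'\in\lambda+\mf z_{\mathbb R}$ is a general point close to $y$, then $G_{y'}=L$, and $\bP_{y'}$ is the preimage in $\bP_y$ of a parabolic subgroup $P'=LU'$ of $G_y$. We have
\begin{equation}\label{eq:wall}
\bP_y\times^{\bP_{y'}}\mf X_{y'}=\big(G_y\times^{P'}(X_L\times\mf u')\big)\times\mf g_{y,>0}.
\end{equation}
Hence $\CC[\mf X_{y'}]^{\bP_{y'}}\cong\CC[\mf X_y]^{\bP_y}$, compatibly with $\chi$ and with both gradings. Crossing finitely many walls, we see that these algebras are isomorphic for all $y\in\lambda+\mf z_{\mathbb R}$.

A basis of $\Phi_L$ extends to a basis of $\Phi$, so $\lambda+\mf z_{\mathbb R}$ contains an integral coweight $y$. For this $y$, conjugation by $t^y$ identifies $\mf X_y$ with $\mf X$. Thus $R\cong R_x\cong\CC[S]$, and it remains to apply Theorem \ref{thm:finite} and \eqref{eq:char}.
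\end{proof}

\section{The Hitchin base of a curve}\label{sec:global}

For each $i$ let $\lambda_i$, $\mf z_i$, $x_i$, $S_i$ be the data attached to $\cO_i$; we conjugate them so that the positive roots are the same for all $i$. Choose local coordinates $t_i$ at $c_i$, and trivialize $\omega_C(D)$ near $c_i$ by $dt_i/t_i$. Put
\[
\mc B=\mc H\times_{\prod_i\mf c[[t_i]]}\prod_iS_i.
\]

\begin{proof}[Proof of Theorem \ref{thm:global}]
\emph{Step 1: $\mc B$ is an affine space.} It is finite over $\mc H$ by Theorem \ref{thm:finite}. By \eqref{eq:product} it is cut out in $\mc H\times\prod_i(S_i)_{<n}$ by $krn$ equations, homogeneous for the degree. It suffices to show that their differentials at the origin are independent, since each equation then eliminates a variable.

We have $\alpha(x_i)<\hgt\alpha+1$ for all $\alpha>0$. So the image of the tangent space of $S_i$ contains all multiples of $t_i^{d_j}$ in the $j$-th coordinate. The coefficients of lower order can be prescribed arbitrarily by elements of $\mc H$, because $H^1(C,\omega_C^{d_j})=0$. This proves the independence.

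Induction of orbits preserves codimension, so the number $\delta$ attached to $\cO_i$ equals $|\Phi^+|-\frac12\dim\dd(\cO_i)$. Together with $\dim\mc H=(g-1)\dim G+k(|\Phi^+|+r)$, this gives the stated dimension.

\emph{Step 2: passage to parahoric bundles.} For $\mathbf y=(y_i)$ with $y_i\in\lambda_i+\mf z_{i,\mathbb R}$, let $\mr{Bun}_{\mathbf y}$ be the stack of $G$-bundles with parahoric structure $\bP_{y_i}$ at $c_i$. It is very good: for each $n>0$, the bundles with $n$-dimensional automorphism group have codimension greater than $n$ \cite{BKV}. This is proved there for the simply connected group. Each component of our stack is \'etale covered by such a stack, after shifting $y_1$ by a coweight.

Let $\mc N_{\mathbf y}$ be the stack of these bundles with a Higgs field lying in $\mf g_{y_i,\ge0}\,dt_i/t_i$ near $c_i$. Consider the residue map
\[
\mc N_{\mathbf y}\to\prod_i[\operatorname{Lie}G_{y_i}/G_{y_i}].
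\]
Locally over the stack of framed bundles, each fibre is given by inhomogeneous linear equations, whose homogeneous parts define $T^*\mr{Bun}_{\mathbf y}$. By very goodness, each fibre is a local complete intersection of the expected dimension, with a dense open part which is an affine bundle over the framed bundles with finite automorphism group. So on each connected component the residue map is flat with integral fibres.

Let $\mc M_{\mathbf y}$ be the base change of $\mc N_{\mathbf y}$ to $\prod_i[X_{y_i}/G_{y_i}]$. Its connected components are integral. By \eqref{eq:wall} and flat base change, their algebras of functions do not depend on $\mathbf y$. If all $y_i$ are integral coweights, then $\mc M_{\mathbf y}\cong\mc M$. So we may replace $\mc M$ by $\mc M_{\mathbf x}$, where $\mathbf x=(x_i)$.

\emph{Step 3: a section.} Theorem \ref{thm:slice} gives invariant retractions $\mf X_{x_i}\to S_i$ compatible with $\chi$. They define a morphism $\pi:\mc M_{\mathbf x}\to\mc B$ over $\mc H$. Let $(a,s_1,\dots,s_k)\in\mc B$. The Hitchin section for the line bundle $\omega_C(D)$ attaches to $a$ a Higgs bundle whose field near $c_i$ lies in the Kostant slice $\mf c[[t_i]]$. This field is conjugate to $\gamma(s_i)$ by a unique element of $\exp t_i\mf n[[t_i]]$, which depends algebraically on $s_i$. Use this element to put a $\bP_{x_i}$-structure on the bundle, and use $s_i$ to lift the residue. This defines a section of $\pi$.

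\emph{Step 4: functions.} Let $F$ be a regular function on a component of $\mc M_{\mathbf x}$. Call a point of $\mc H$ or $\mc B$ \emph{good} if the corresponding Higgs fields are regular semisimple at the generic point of $C$. Two Higgs bundles over the same good point of $\mc H$ are isomorphic away from finitely many points, since tori over $\CC(C)$ have trivial $H^1$. Beilinson--Drinfeld Grassmannians for parahoric group schemes are ind-projective, so the fibre over a good point is covered by countably many projective varieties. As in Theorem \ref{thm:slice}, it follows that $F$ is algebraic over $\CC[\mc B]$.

On the component containing the section, the generic fibre of $\pi$ is connected and has a rational point. Hence it is geometrically connected. Over a good point we can make a Hecke modification at a point of $C\setminus D$ where the Higgs field is regular semisimple, along any cocharacter of its centralizer. Such modifications preserve $\pi$ and permute the components transitively. So every component has a geometrically connected generic fibre, and its image contains all good points of $\mc B$. Therefore $F$ is a rational function on $\mc B$ with no poles at good points.

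It remains to show that the closed cone of points which are not good contains no divisor of $\mc B$. By Theorem \ref{thm:local}, $\chi(S_i)$ contains $\chi(t_i\mf g[[t_i]])$. So the image of the finite map $\mc B\to\mc H$ contains $\mc H_0=\bigoplus_jH^0(C,\omega_C^{d_j})$. A divisor in our cone would be given by a homogeneous equation, so its image would meet $\mc H_0$ in codimension at most one. But evaluation at two general points of $C$ maps $\mc H_0$ onto $\mf c\times\mf c$, so the points of $\mc H_0$ which are not good have codimension at least two. Hence $F\in\CC[\mc B]$.
\end{proof}

\end{document}
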